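# Stable and flat separation singularities for the three-dimensional Prandtl equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the unsteady Prandtl equations over a two-dimensional wall, with viscosity, the no-slip condition and an arbitrary analytic outer flow. In 1990, van Dommelen and Cowley predicted that three-dimensional boundary layers separate by erupting above one point of the wall, while the horizontal positions of the particles remain smooth. We prove that this happens. For an open set of data, without symmetry, the eruption is a ridge of height $(T-t)^{-1/4}$. We also construct countably many flat ridges, as well as eruptions with no planar counterpart, in which both horizontal directions collapse at once. These are columns of height $(T-t)^{-2+1/(2k)}$ and a swirling column of height $(T-t)^{-1}$.

## 1. Introduction

We study the Prandtl system

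$$
\begin{cases}
\partial_tu+u\cdot\nabla_xu+v\,\partial_yu=\partial_y^2u+F,\qquad \operatorname{div}_xu+\partial_yv=0,\\
(u,v)|_{y=0}=0,\qquad u\to U\ \text{ as }y\to\infty,
\end{cases}\tag{1.1}
$$

where $x\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, $y\ge0$, $u\in\mathbb R^2$ and $v\in\mathbb R$. The outer flow $U(t,x)$ is given, and $F=\partial_tU+U\cdot\nabla_xU$ is minus its pressure gradient. We assume that for $t\in[0,1]$, $U$ extends holomorphically to some tube $|\operatorname{Im}x|<3r_0$, with all derivatives in $(t,x)$ bounded.

System (1.1) describes a slightly viscous fluid near a wall. Its singularities correspond to unsteady separation, in which fluid is thrown from the boundary layer into the outer flow.

The Cauchy problem is locally well posed for analytic data [SC] and for data of Gevrey class 2 in $x$ [LMY]. It is linearly ill posed in Sobolev spaces [GD], and in three dimensions this occurs even around monotone shear flows [LWY].

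We first recall some results for planar flows. Van Dommelen and Shen [VS] found a singularity numerically. E and Engquist [EE], and Kukavica, Vicol and Wang [KVW], proved blow-up for a closed equation satisfied by $\partial_xu$ on a symmetry axis. Collot, Ghoul, Ibrahim and Masmoudi [CGIM] described this blow-up and continued the solution in a shrinking neighbourhood of the axis. Collot, Ghoul and Masmoudi [CGM] identified the generic singularity of the system *without viscosity*. For steady separation, see [DM, DGIM].

In three dimensions the theory has remained formal. Van Dommelen and Cowley [VC] assumed that the horizontal position of a particle stays a smooth function of its label. They deduced that, without symmetry, separation starts at a point as a crescent-shaped ridge. They also analysed eruptions on an axis of symmetry, such as the one computed by Bodonyi and Stewartson [BS] over a rotating disk. To our knowledge, neither the smoothness assumption nor any of these pictures has been established for (1.1).

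To state our results, let $k\ge1$, $a\in\mathbb R^2$ and $b\in\mathbb R$, and consider the following maps and exponents.

| profile | $\Xi(a,b)$ | $\kappa$ | $\gamma$ |
|---|---|---|---|
| ridge $(\mathrm R_k)$ | $\big((1+a_1^{2k}+a_2^{2k})a_1+b^2,\ a_2\big)$ | $\frac1{2k}$ | $\frac12-\frac1{4k}$ |
| column $(\mathrm C_k)$ | $(1+a_1^2+a_2^2+b^{2k})\,a$ | $\frac12$ | $2-\frac1{2k}$ |
| swirling column $(\mathrm S)$ | $(1+a_1^2+a_2^2)\,a+b\,a^\perp$ | $\frac12$ | $1$ |

Each $\Xi(\cdot,b)$ is a diffeomorphism of $\mathbb R^2$. Let $\mathsf a(\cdot,b)$ be its inverse, and set

$$
\mathcal Y(\mathcal X,b)=\int_{-\infty}^b\frac{db'}{\det\nabla_a\Xi(\mathsf a(\mathcal X,b'),b')},\qquad \mathcal Y^*(\mathcal X)=\mathcal Y(\mathcal X,+\infty)<\infty .
$$

The profile $\Theta$ is defined on $\{0<\mathcal Y<\mathcal Y^*(\mathcal X)\}$ by $\Theta(\mathcal X,\mathcal Y(\mathcal X,b))=-\mathsf a(\mathcal X,b)$.

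With $\tau=T-t$, the horizontal similarity variable $\mathcal X$ is defined for columns by $x=x_*(t)+c_1\tau^{3/2}\mathcal X$. For ridges it is defined by

$$
x=x_*(t)+z\,n^\perp+\big(\Gamma(t,z)+c_1\tau^{1+\frac1{2k}}\mathcal X_1\big)n,\qquad z=c_2\tau^{\frac1{2k}}\mathcal X_2 .
$$

**Definition 1.1.** A smooth solution of (1.1) on $[0,T)$ *separates with profile $\Xi$* if there are smooth functions $x_*$ and $\Gamma$, a unit vector $n$, constants $c_i>0$, an invertible matrix $\mathsf M$ and a vector $u_*\ne U_*:=U(T,x_*(T))$ with the following properties.

(i) The horizontal position of a particle is a $C^\infty$ function of time and label up to $t=T$. Every $\partial_y^ju$ stays bounded, and $u$ extends smoothly to $t=T$ for $x\neq x_*(T)$.

(ii) Locally uniformly on $\{0<\mathcal Y<\mathcal Y^*(\mathcal X)\}$,
$$\tau^{-\kappa}\big(u(t,x,c_0\tau^{-\gamma}\mathcal Y)-u_*\big)\to \mathsf M\,\Theta(\mathcal X,\mathcal Y)\quad\text{as }t\to T.$$

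(iii) Locally uniformly in $\mathcal X$, the displacement flux satisfies
$$\tau^{\gamma}\int_0^\infty(U-u)\,dy\to c_0\,(U_*-u_*)\,\mathcal Y^*(\mathcal X).$$

**Theorem 1.** *For every outer flow $U$, every profile $(\mathrm R_k)$, $(\mathrm C_k)$ or $(\mathrm S)$, and every sufficiently small $T>0$, there is a smooth solution of (1.1) on $[0,T)$ that separates with this profile.*

The next result uses the space $\mathcal B$ and the compatibility conditions of Section 2.2.

**Theorem 2.** *For every outer flow $U$, there are a labelling $(x_0,y_0)$ of the fluid domain and a nonempty, relatively open set $\mathcal O$ of compatible functions in $\mathcal B$ with the following property. For each $u_0\in\mathcal O$, system (1.1) has a smooth solution with initial velocity $u_0\circ(x_0,y_0)^{-1}$ that separates in finite time with profile $(\mathrm R_1)$.*

**Remark 1.2 (Comments on the results).** Theorem 2 gives the ridge of [VC], of length $\tau^{1/2}$, width $\tau^{3/2}$ and height $\tau^{-1/4}$. The profile $(\mathrm S)$ has the height found in [BS]. Neither theorem assumes any symmetry of $U$ or of the solution, and the singularity always lies above a single point of the wall.

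Our data are analytic along a family of material layers and are close to the singular time. Uniqueness is proved among solutions that are analytic along the same layers. In Theorem 2, these layers depend on $u_0$ through one parameter. We do not classify all singularities of (1.1).

**Remark 1.3 (Difficulty and strategy of the proof).**

- We follow the idea of Duong, Nouaili and Zaag [DNZ] for the complex Ginzburg–Landau equation. They place the singularity at a scale much larger than the diffusive one. The profile then comes from an ODE in time, and the unfavourable structure of the equation no longer prevents blow-up. Finitely many modes are controlled by a shrinking set and a topological argument, as in [BK, MZ]. Here the vertical scale is $\tau^{-\gamma}\gg\tau^{1/2}$, and the ODE is Newton's law for each particle.

- The new difficulty is that the viscous term loses a horizontal derivative, while the radius of analyticity tends to zero. We work on the complex tube $|\operatorname{Im}x|<\delta\tau^{3/2}$. It is just thin enough for the equation to stay parabolic, and just thick enough to absorb the loss. Shrinking complex domains are classical for (1.1); see [SC].

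- On this tube, we bound Lagrangian derivatives of every order by one fixed power of $1/\tau$. Integration in time then removes this power. This resembles Christodoulou's descent scheme for shocks [C]. The Lagrangian viewpoint and the recipe for the profiles come from [VS, VC, CGM].

**Structure of the paper.** Section 2 sets up the problem. Section 3 proves both theorems from two technical propositions, which are established in Sections 4 and 5.

## 2. Formulation of the problem

### 2.1. Lagrangian variables

Label the particles by $(X,Y)\in\mathbb T^2\times[0,\infty)$ in a volume-preserving way, with $Y=0$ on the wall. The labels need not be the initial positions. Let $x(t,X,Y)$ be the horizontal position, and set

$$
Q=\nabla_Xx,\qquad q=\det Q,\qquad \{f,g,h\}=\det\frac{\partial(f,g,h)}{\partial(X_1,X_2,Y)},\qquad Dh=\{x_1,x_2,h\}.
$$

Incompressibility gives $\partial_y=D$. Hence (1.1) becomes

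$$
x_t=u,\qquad u_t=D\omega+F(t,x),\qquad \omega=Du,\qquad u|_{Y=0}=0. \tag{2.1}
$$

From now on $\partial_t$, $\partial_Y$ and $\nabla=\nabla_{X,Y}$ are Lagrangian derivatives.

While $q>0$, each layer $\{Y=\mathrm{const}\}$ is a graph over the wall, so $(x,Y)$ are also coordinates. We write $\partial_t'$, $\partial_Y'$ and $\nabla_x$ for derivatives in these coordinates. Then

$$
\partial_t=\partial'_t+u\cdot\nabla_x,\qquad D=q\,\partial_Y',\qquad \partial'_Y=\partial_Y-(Q^{-1}x_Y)\cdot\nabla_X,\qquad \nabla_xu=Q_tQ^{-1},
$$

and (2.1) reads

$$
\partial_t'u+u\cdot\nabla_xu=q\,\partial_Y'(q\,\partial_Y'u)+F,\qquad \partial_t'q+u\cdot\nabla_xq=q\operatorname{div}_xu. \tag{2.2}
$$

Conversely, a solution of (2.2) gives a solution of the equations in (1.1) through

$$
y(t,x,Y)=\int_0^Y\frac{dY'}{q(t,x,Y')},\qquad v=\partial_ty. \tag{2.3}
$$

Formally, if $\nabla x$ loses rank at some label, then $D$ vanishes there, and (2.1) reduces to $x_{tt}=F$. If $x$ stays smooth, then $x=x(T)-\tau u(T)+O(\tau^2)$. The maps $\Xi$ are leading quasi-homogeneous parts of this expansion, and (2.3) produces the eruption.

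### 2.2. Data and regular solutions

Let $\mathcal A$ be the Fréchet space of real functions of $(X,Y)$ that extend holomorphically in $X$ to $|\operatorname{Im}X|<r_0$, with all derivatives in $(X,Y)$ bounded. Define $\mathcal B$ in the same way with $2r_0$ in place of $r_0$, requiring in addition a bounded holomorphic extension in $Y$ to the disc $|Y-1|<\frac14$.

A *datum* is a pair $(x_0,u_0)$ with $x_0-X,\,u_0\in\mathcal A$, such that $x_0=X$ for $Y\le\frac14$, $\inf\det\nabla_Xx_0>0$, and $u_0$ is *compatible*. This means two things:

- all the time derivatives $\partial_t^ju|_{t=0}$, $j\ge0$, computed from (2.1), vanish at $Y=0$;
- $|u_0-U(0,x_0)|\le Ce^{-Y}$.

The $j$-th wall condition prescribes $\partial_Y^{2j}u_0(X,0)$ in terms of normal derivatives of lower order. So Borel's lemma provides compatible functions, which can be modified freely on compact subsets of $\{Y>0\}$. The initial height $y_0$ is given by (2.3).

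A real solution of (2.2) with $q>0$ is *regular with radius $R(t)$* if:

- $u$, $q^{\pm1}$ and $X(t,x,Y)-x$ extend holomorphically to $|\operatorname{Im}x|<R(t)$;
- all their derivatives are bounded on $|\operatorname{Im}x|\le\theta R(t)$, for each $\theta<1$, on compact time intervals.

It is *regular* if this holds for some continuous $R>0$.

**Proposition 2.1 (Local in time solution).** *Suppose that at time $t_0$ the functions $u$, $q$ and $X-x$ are holomorphic in $|\operatorname{Im}x|<R_0\le r_0$, with all derivatives bounded, and satisfy the wall conditions. Suppose also that $\operatorname{Re}q^2\ge c>0$ and $|\nabla_xu|\le L$ there. If $L'>L$, then on some interval $[t_0,t_0+h]$ there is a regular solution with radius $R_0e^{-L'(t-t_0)}$. Two regular solutions with the same datum coincide.*

This is proved in Section 5.

## 3. Proof of Theorems 1 and 2 assuming some technical results

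### 3.1. Definition of a shrinking set

**Definition 3.1.** Let $K\ge1$ and $\tau=T-t$. A solution belongs to $\mathcal S_K(t)$ if, at every real label, $q>0$ and

$$
|Q^{-1}|\le\frac K\tau,\qquad |Q_tQ^{-1}|\le\frac6{5\tau},\qquad |\nabla_XQ|^2\le K|Q|,\qquad |\nabla_Xq|^2\le Kq|Q| . \tag{3.1}
$$

We use the operator norm, so that $|Q^{-1}|=|Q|/|q|$.

**Proposition 3.2 (A priori estimates).** *Given $K$, there are $\delta,T_0>0$ such that the following holds for $T\le T_0$. Suppose that a regular solution belongs to $\mathcal S_K(t)$ for all $t\in[0,t_1)$, where $t_1\le T$. Then it is regular with radius $\delta\tau^{3/2}$. On this tube, for every multi-index $\nu$,*

$$
|\partial_{t,X,Y}^\nu(x-X)|\le C_\nu,\qquad |Q^{-1}|\le C/\tau. \tag{3.2}
$$

*If $t_1<T$, the solution extends beyond $t_1$. The constants $\delta$, $T_0$, $C$ and each $C_\nu$ depend only on $K$, $U$ and bounds for finitely many seminorms of $(x_0-X,u_0)$. In particular, they do not depend on $T$ or $t_1$.*

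This is proved in Section 4. It has two immediate consequences. First,

$$
\|x-x_0-tu_0\|_{C^j}+T\|u-u_0\|_{C^j}\le C_jT^2. \tag{3.3}
$$

Second, $w=u-U(t,x)$ solves $w_t=D^2w-w\cdot\nabla_xU$, and $D^2$ has bounded coefficients. Comparing $|w|^2$ with $Ce^{Ct-2Y}$ gives

$$
|u-U|\le Ce^{-Y}. \tag{3.4}
$$

So the condition at infinity in (1.1) is satisfied.

### 3.2. Preparation of initial data

Let $\eta=Y-1$ and $P_*=(0,1)$, and let $r$ be the distance to $P_*$. Fix $\chi\in C_c^\infty((\frac12,\frac32))$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac34,\frac54]$. Write $\sin X=(\sin X_1,\sin X_2)$. Choose a compatible $\bar u\in\mathcal B$ with

$$
\bar u=u^0-\sin X\quad\text{for }\tfrac12\le Y\le\tfrac32,
$$

where $u^0\ne U(0,0)$ is a constant vector. We now define a model $\bar x$ for the map at time $T$. Its Jacobian matrix and determinant are denoted by $\bar Q$ and $\bar q$.

**Ridges.** Let $S$ be the odd trigonometric polynomial with $S'=1-s_k\sin^{2k}(X_1/2)$, where $s_k>0$ gives this function mean zero. Set

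$$
\bar x=\big(X_1-\psi\,S(X_1)+\chi\eta^2,\ X_2\big),\qquad \psi=\chi\,(1-\eta^2)\big(1-\tfrac12\sin^{2k}\tfrac{X_2}2\big).
$$

Then $\bar q=1-\psi+s_k\psi\sin^{2k}(X_1/2)$.

**Columns.** Let $e$ range over $(1,0),(0,1),(1,1),(1,-1)$, with weights $c_e=\frac23,\frac23,\frac16,\frac16$. Set

$$
\bar x=X-\chi\,(1-\eta^{2k})\sum_ec_e\sin(e\cdot X)\,e+\varsigma\,\chi\,\eta\,(\sin X)^\perp .
$$

For $(\mathrm C_k)$ we take $\varsigma=0$. For $(\mathrm S)$ we take $k=1$ and a small $\varsigma>0$. We have $\sum c_e\,e\otimes e=I$, and

$$
G(X):=\sum_ec_e(1-\cos e\cdot X)\,e\otimes e=\tfrac16\nabla(|X|^2X)+O(|X|^4),\qquad G\ge c|X|^2I\ \text{ on }[-\pi,\pi]^2.
$$

The symmetric part of $\nabla(\sin X)^\perp$ is $O(|X|^2)$. So the symmetric part of $\bar Q$ is positive definite away from $P_*$.

In all cases, $\bar q$ is bounded below by a positive constant outside any neighbourhood of $P_*$. Near $P_*$ we use the weight

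$$
\Lambda=\tau+|X|^{2k}+\eta^2\ \ (\mathrm R_k),\qquad \Lambda=\tau+|X|^2+\eta^{2k}\ \ (\mathrm C_k),\qquad \Lambda=\tau+|X|^2+|\eta|\ \ (\mathrm S).
$$

### 3.3. Reduction to a finite dimensional problem

Let the datum and the time $T\le T_0$ depend continuously on a parameter $\mathbf p$ in a closed parallelepiped of $\mathbb R^m$. Let $\mathbf n(t,\mathbf p)\in\mathbb R^m$ depend continuously on $t$, on $T$, and on finitely many derivatives of the solution on a compact set. We use the maximum norm on $\mathbb R^m$.

**Lemma 3.3.** *Assume that:*

*(a) as long as $|\mathbf n|\le1$, the solution belongs to $\mathcal S_K(t)$;*

*(b) at such times, $|n_i|=1$ implies $\frac d{dt}|n_i|>0$;*

*(c) on the boundary of the parallelepiped, $|\mathbf n(0,\cdot)|\ge1$ and $\mathbf n(0,\cdot)$ has nonzero degree.*

*Then for some $\mathbf p$, the solution exists on $[0,T)$ and satisfies $|\mathbf n|\le1$ there.*

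*Proof.* Suppose not. By (a) and Proposition 3.2, each $\mathbf p$ has a first time $s(\mathbf p)<T$ at which $|\mathbf n|\ge1$.

Let $\mathbf p_j\to\mathbf p$ and $s(\mathbf p_j)\to s_\infty$. If $s_\infty=0$, then $|\mathbf n(0,\mathbf p)|\ge1$ and $s(\mathbf p)=0$. Otherwise, by (3.2) and uniqueness, the corresponding solutions converge to the solution with parameter $\mathbf p$, which satisfies $|\mathbf n|\le1$ on $[0,s_\infty)$. Our assumption excludes $s_\infty=T$. Hence $|\mathbf n(s_\infty,\mathbf p)|=1$, and (b) gives $s_\infty=s(\mathbf p)$.

Thus $\mathbf p\mapsto\mathbf n(s(\mathbf p),\mathbf p)$ is continuous and never vanishes. It equals $\mathbf n(0,\mathbf p)$ on the boundary, which contradicts (c). ∎

To check (a), we may assume (3.1), and hence (3.3), provided that we recover (3.1) with better constants. The same computation applies to the datum itself. The constant $K$ will depend only on the model, and $T$ is chosen small afterwards.

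**The parameters for Theorem 1.** Let $\ell=4k$, and let $j_\ell$ denote the vector of Taylor coefficients of order at most $\ell$ at $P_*$. We take

$$
x_0=\bar x-T\chi\bar u+\Pi_1,\qquad u_0=\bar u+\Pi_2,
$$

where $\Pi_1,\Pi_2$ are $\mathbb R^2$-valued linear combinations of $\chi\,(\sin X)^\nu\eta^i$ with $|\nu|+i\le\ell$. Set

$$
\mathbf d_1=j_\ell(x+\tau u-\bar x),\qquad \mathbf d_2=j_\ell(u-\bar u),\qquad \mathbf n=(\tau^{-3/2}\mathbf d_1,\ \tau^{-1/2}\mathbf d_2).
$$

The map $(\Pi_1,\Pi_2)\mapsto\mathbf n(0)$ is a linear isomorphism. Taking the preimage of the unit cube as parameter set gives (c). By (3.2),

$$
\mathbf d_1'=\tau\,j_\ell u_t=O(\tau),\qquad \mathbf d_2'=j_\ell u_t=O(1). \tag{3.5}
$$

These rates are much smaller than $\tau^{1/2}$ and $\tau^{-1/2}$ respectively, which gives (b).

For (a), let $E=x-\bar x+\tau\bar u$. Near $P_*$, (3.3) gives $\|E\|_{C^{\ell+1}}\le CT^{3/2}$, while $|j_\ell E|\le2\tau^{3/2}$. Since $r^{2k}\le C\Lambda$, Taylor's formula gives $|\nabla E|+|\nabla^2E|=o(\Lambda)$. Here $o(1)$ denotes a quantity that is small when $r$ and $T$ are small. Therefore

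$$
Q=\bar Q+\tau I+o(\Lambda),\qquad \nabla_XQ=\nabla_X\bar Q+O(\Lambda),\qquad Q_t=-I+o(1).
$$

*Ridges.* The matrix $\bar Q$ is triangular, with diagonal $(\bar q,1)$ and off-diagonal entry $O(|X|^{2k})$. So $|Q|=1+o(1)$ and $q=(1+o(1))(\bar q+\tau)\asymp\Lambda$. The last condition in (3.1) follows from Glaeser's inequality $|\nabla_Xq|^2\le2q\,\|\nabla_X^2q\|_\infty$, valid for nonnegative functions on the torus.

*Columns.* Let $J$ be the rotation by $\pi/2$. Then

$$
Q=(\tau+\eta^{2k})I+G+\varsigma\eta J+o(\Lambda).
$$

For symmetric $A$ we have $\det(A+sJ)=\det A+s^2$. So the main part has both singular values comparable to $\Lambda$. They are at least $\tau$, because its symmetric part is at least $\tau I$. Hence $|Q|\asymp\Lambda$ and $q\asymp\Lambda^2$. Moreover $|\nabla_XQ|\le C(|X|+\Lambda)\le C\Lambda^{1/2}$, and so $|\nabla_Xq|\le C\Lambda^{3/2}$.

In both cases, $|Q^{-1}|$ and $|Q_tQ^{-1}|$ are at most $(1+o(1))/\tau$ near $P_*$. Away from $P_*$, $x$ is close to $\bar x$ in $C^3$ and $q\ge c$. This proves (a).

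**The parameters for Theorem 2.** Let $\bar x$ be the model for $(\mathrm R_1)$. Near $P_*$,

$$
\bar q=\tfrac12X_1^2+\tfrac18X_2^2+\eta^2+O(r^4),\qquad \partial_Y\bar x_1=2\eta\,(1+O(r)).
$$

Fix a small $\mu>0$ and set $x_0=\bar x-\mu\chi\bar u$. Let $\mathcal O$ consist of the compatible $u_0\in\mathcal B$ for which a large, fixed, finite set of seminorms of $u_0-\bar u$ are less than $\mu$. Now $o(1)$ refers to $\mu\to0$.

We may not change the initial flow, so our parameters are the time $T$ and the tilt of the layers. Let $\chi_1\in C_c^\infty((\frac78,\frac98))$ equal $1$ near $1$. Define $\Phi_\lambda(X,Y)=(\hat X_1,X_2,\hat Y)$ by

$$X_1=\hat X_1-\lambda\chi_1'(Y)\cos\hat X_1,\qquad \hat Y=Y+\lambda\chi_1(Y)\sin\hat X_1 .
$$

This map has the generating function $\hat X_1Y-\lambda\chi_1(Y)\cos\hat X_1$, so it preserves volume. The pair $(x_0,u_0)\circ\Phi_\lambda$ is a datum with bounds uniform in $\lambda$, and it describes the same Eulerian velocity. We take

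$$
|T/\mu-1|\le\tfrac1{10},\qquad |\lambda|\le\mu^{3/4}.
$$

By (3.3), $q$ is close to $\bar q$ in $C^3$. It therefore has a unique minimum point $P(t)$, which is nondegenerate and satisfies $|P'|\le C$. Set

$$
n_1=\frac{20}{\tau}\big(q(t,P(t))-\tau\big),\qquad n_2=\tau^{-3/4}\det(\partial_Yx,\partial_{X_2}x)(t,P(t)).
$$

If $|n_1|\le1$, then $q\ge\frac{19}{20}\tau$. Near $P_*$, both $|Q|$ and $|Q_t|$ are close to $1$. With Glaeser's inequality, this gives (a).

We have $\frac d{dt}q(t,P(t))=q_t=-1+o(1)$, and the determinant in $n_2$ has a bounded time derivative. This gives (b).

Near $P_*$, $\Phi_\lambda(X,Y)=(X,Y+\lambda\sin X_1)$. So the Jacobian determinant of $\bar x\circ\Phi_\lambda$ is $\bar q+2\lambda\eta+O(|\lambda|r^2+\lambda^2r)$. It follows that $P(0)=(0,0,1-\lambda)+O(\mu)$, and

$$
n_1(0)=\frac{20}T\big(\mu-T+o(\mu)\big),\qquad n_2(0)=T^{-3/4}\big(-2\lambda+o(\mu^{3/4})\big).
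$$

On each pair of opposite faces of the parameter set, the corresponding component exceeds $1$ in modulus and takes opposite signs. This gives (c).

### 3.4. Conclusion of Theorems 1 and 2

Consider the solution given by Lemma 3.3. By (3.2), $x$ is smooth up to $t=T$. The function $q(T,\cdot)$ vanishes at exactly one label, which we again call $P_*=(X_*,Y_*)$. Property (i) follows from (2.3) and $\partial_y=D$.

Set $x_*(t)=x(t,P_*)$ and $u_*=u(T,P_*)$. For small $T$ we have $u_*\neq U_*$.

*Step 1: expansion of the map.* In Theorem 1, $\mathbf d_1$ and $\mathbf d_2$ vanish at $t=T$. So (3.5) gives

$$
|\nabla^jE|\le C(\tau^2+r^{\ell+1-j})\quad(j\le2),\qquad |u-\bar u|\le C(\tau+r^{\ell+1}). \tag{3.6}
$$

For columns, put $X=\sqrt{6\tau}\,a$. Put $\eta=\tau^{1/(2k)}b$ for $(\mathrm C_k)$, and $\eta=\tau b/\varsigma$ for $(\mathrm S)$. Then

$$
x-x_*(t)=\sqrt6\,\tau^{3/2}\big(\Xi(a,b)+o(1)\big),\qquad u-u_*=-\sqrt{6\tau}\,\big(a+o(1)\big).
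$$

From here on, $o(1)\to0$ as $t\to T$, locally uniformly in $(a,b)$. The expansions of $x$ also hold after one derivative in $a$.

For ridges, $\nabla x(T,P_*)$ has rank one. In Theorem 2 this is because both $q$ and $\det(\partial_Yx,\partial_{X_2}x)$ vanish there, while $\partial_{X_2}x\ne0$. Let $n$, close to $(1,0)$, be a unit vector orthogonal to its range. Set

$$
f=n\cdot(x-x_*(t)),\qquad z=n^\perp\cdot(x-x_*(t)).
$$

Near $P_*$ we use $z$ as a coordinate in place of $X_2$. The derivative of $f$ in $X_1$ at fixed $z$ is $q/\partial_{X_2}z$. We also replace $X_1$ and $Y$ by

$$
\xi=X_1-X_{*1}-m_1z,\qquad \eta=Y-Y_*-m_2z,
$$

and let $\Gamma(t,z)$ be the value of $f$ at $\xi=\eta=0$. Give $\tau$, $\xi$, $z$, $\eta$ the weights $1$, $\frac1{2k}$, $\frac1{2k}$, $\frac12+\frac1{4k}$. We claim that, for some positive constants $A_i$,

$$
f=\Gamma(t,z)+A_1\tau\xi+A_2\xi^{2k+1}+A_3\xi z^{2k}+A_4\eta^2+\text{terms of higher weight}. \tag{3.7}
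$$

In Theorem 1 this follows from (3.6), with $m_1=m_2=0$.

In Theorem 2 we have $k=1$. The other possible monomials are $\xi$, $\eta$, $\xi^2$, $\xi z$, $\xi\eta$, $\eta z$ and $\xi^2z$. The first two are absent because $\nabla f(T,P_*)=0$. The next three are absent because $P_*$ is a minimum of $q(T,\cdot)$. The last two are removed by choosing $m_2$ and then $m_1$, both small. The $A_i$ are positive because they are close to their values for $\bar x$.

Rescaling $(\xi,z,\eta)$ by their weights, with suitable constants, turns $(f-\Gamma,z)$ into $\Xi(a,b)+o(1)$. Also

$$
u-u_*=\xi\,\partial_\xi u+z\,\partial_zu+o(\tau^{1/(2k)}),
$$

where the matrix $(\partial_\xi u,\partial_zu)$ at $(T,P_*)$ is close to $-I$.

*Step 2: domination.* Fix $\mathcal X$ in a compact set, and consider the vertical line above the corresponding point $x$. Outside a small neighbourhood of $P_*$, we have $q\ge c$. Inside it, for columns, $q\asymp\Lambda^2$ gives $q\ge c\tau^2(1+b^2)$.

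For ridges, $z$ is constant on the line, and $q\asymp\tau+\xi^{2k}+z^{2k}+\eta^2$. Integrating $\partial_\xi f\asymp q$ gives

$$
|f-f|_{\xi=0}|\le Cq^{1+\frac1{2k}}.
$$

At $\xi=\eta=0$ we have $\partial_\eta f=O(\tau)$, and $\partial_\eta^2f\ge c$ nearby. Hence $f|_{\xi=0}-\Gamma\ge c\eta^2-C\tau^2$. Since $|f-\Gamma|\le C\tau^{1+\frac1{2k}}$ on the line, we obtain $\eta^2\le Cq^{1+\frac1{2k}}$. That is,

$$
q\ge c\,\tau\big(1+|b|^{\frac{4k}{2k+1}}\big),\qquad \tfrac{4k}{2k+1}>1 .
$$

*Step 3: passage to the limit.* By Step 1, the rescaled line converges to the curve $a=\mathsf a(\mathcal X,b)$, and the rescaled $q$ converges to a positive multiple of $\det\nabla_a\Xi$. By Step 2, dominated convergence applies in (2.3). It gives

$$
y=c_0\tau^{-\gamma}\big(\mathcal Y(\mathcal X,b)+o(1)\big).
$$

Since $\mathcal Y$ is strictly increasing in $b$, this relation can be inverted, and the expansion of $u$ gives (ii). Finally, $\int(U-u)\,dy=\int(U-u)\,q^{-1}dY$. The same argument and (3.4) give (iii). ∎

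## 4. A priori estimates

In this section we prove Proposition 3.2. Let $\rho=\delta\tau^{3/2}$, and call $\{|\operatorname{Im}x|<\rho(t),\ Y\ge0\}$ the *tube*. In Sections 4.1–4.3 we assume that the solution satisfies (3.1), and that it is holomorphic with bounded derivatives on a larger tube.

Fix a smooth $\phi(Y)$ with $\phi(0)=0$, $\phi>0$ for $Y>0$, and $\phi=1$ for $Y\ge\frac14$. We use the commuting fields

$$
V=(\partial_t,\ \partial_{X_1},\ \partial_{X_2},\ \phi\,\partial_Y).
$$

They preserve holomorphy in $x$ and are tangent to the wall. Our bootstrap hypothesis is

$$
|V^\beta(x-X)|+|V^\beta\omega|\le M_\beta\quad\text{on the tube, for }|\beta|\le m. \tag{$H_m$}
$$

Constants denoted by $C_0$ depend only on $K$, $U$ and the $M_\beta$ with $|\beta|\le6$. Constants denoted by $C_n$ may also depend on $n$, on finitely many seminorms of the datum, and on the $M_\beta$ with $|\beta|\le n/2+2$.

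System (2.1) is polynomial in the derivatives of $x$ and $u$. So the initial value of each $V^\beta(x-X)$ and $V^\beta\omega$ is bounded on $|\operatorname{Im}X|<r_0$ *independently of $T$*.

### 4.1. Estimates on the tube

**Lemma 4.1.** *Assume $(H_m)$ with $m\ge6$. If $\delta$ and $T$ are small in terms of $C_0$, then on the tube*

$$
|Q^{-1}|\le\frac{C_0}\tau,\qquad |\nabla_xu|\le\frac5{4\tau},\qquad |\arg q|\le\frac\pi6,\qquad |\partial_Y'q|\le\frac{C_0}{\sqrt\tau}. \tag{4.1}
$$

*Complex trajectories stay in the tube when followed backward in time. The functions $\nabla V^\beta(x,u,\omega)$ are bounded for $|\beta|\le m-2$. Finally, for every function $h$,*

$$
|\nabla h|\le C_0(|Vh|+|Dh|). \tag{4.2}
$$

*Proof.* Fix $(t,Y)$ and follow the segment from $\operatorname{Re}x$ to $x$. Let $Q^r$ and $q^r$ be the values at the real endpoint. Set $\Sigma=|Q^r|$ and $\sigma=q^r/\Sigma$, so that $\tau/K\le\sigma\le\Sigma$.

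As long as $|Q-Q^r|\le\Sigma/2$ and $|q-q^r|\le q^r/2$, we have $|Q^{-1}|\le3/\sigma$. So the label travels a distance at most $3\rho/\sigma\le C_0\delta\sigma^{1/2}$. Using (3.1) and the bound on $\nabla_X^2Q$, we obtain in turn

$$
|\nabla_XQ|\le C_0\Sigma^{1/2},\qquad |Q-Q^r|\le C_0\delta\Sigma,\qquad |\nabla_X^2q|\le C_0\Sigma,
$$
$$
|\nabla_Xq|\le C_0\Sigma\sigma^{1/2},\qquad |q-q^r|\le C_0\delta q^r .
$$

For small $\delta$, these bounds therefore hold on the whole segment. Moreover, $Q_t$ varies by at most $C_0\delta$. So $\nabla_xu=Q_t\operatorname{adj}(Q)/q$ varies by at most $C_0\delta/\tau$. This proves the first three bounds in (4.1).

Since $u$ is real for real $x$, we get $|\operatorname{Im}u|\le\frac5{4\tau}|\operatorname{Im}x|$. As $\rho'/\rho=-\frac3{2\tau}$, the ratio $|\operatorname{Im}x|/\rho$ is nondecreasing along trajectories.

For $Y\ge\frac14$, $\partial_Y$ is one of the fields $V$. For $Y\le\frac14$ we have $Q=I+O(T)$. There, set $\zeta=Q^{-1}x_Y$. Then

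$$
\partial_Yh=q^{-1}Dh+\zeta\cdot\nabla_Xh,\qquad \zeta_t=q^{-1}Q^{-1}\omega,\qquad \zeta|_{t=0}=0. \tag{4.3}
$$

The second identity is the first one applied to $h=u$, together with $u_Y=\partial_t(Q\zeta)$. It shows that $V^\beta\zeta$ is bounded for $|\beta|\le m-1$, and (4.2) follows. Since $Dx=0$, $Du=\omega$ and $D\omega=u_t-F$, the bounds on $\nabla V^\beta(x,u,\omega)$ follow as well.

Finally, $\partial_Y'q=q_Y-(Q^{-1}x_Y)\cdot\nabla_Xq=O(1+\Sigma\sigma^{-1/2})$. ∎

At $t=0$, the same argument uses only the bounds on the datum. It continues $x_0^{-1}$ holomorphically to the tube, with $|\operatorname{Im}X|\le C_0T^{1/2}<r_0$.

### 4.2. The differentiated equation

The variation of $D$ with respect to $x$ is

$$
\mathcal L_gh:=\{g_1,x_2,h\}+\{x_1,g_2,h\}=(\operatorname{div}_xg)\,Dh-Dg\cdot\nabla_xh .
$$

By Lemma 4.1,

$$
|\mathcal L_gu|+|\mathcal L_g\omega|\le C_0\big(|\nabla_xg|+\tau^{-1}|Dg|\big). \tag{4.4}
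$$

We introduce the pointwise quantities

$$
\mathsf A_n=1+\sum_{1\le|\alpha|\le n}\big(|V^\alpha x|+|V^\alpha u|+|DV^\alpha x|\big),\qquad \mathsf B_n=\sum_{|\alpha|\le n}|DV^\alpha u|,
$$
$$
\mathsf G_n=\sum_{1\le|\alpha|\le n}\big(|\nabla_xV^\alpha x|+\tau^{-1}|DV^\alpha x|\big),\qquad \mathsf S_n=\mathsf A_n+\mathsf B_n+\mathsf G_n .
$$

**Lemma 4.2.** *Assume $(H_m)$ with $m\ge\max(6,n/2+2)$. Let $1\le|\alpha|\le n$, $g=V^\alpha x$ and $f=g_t=V^\alpha u$. Then $f|_{Y=0}=0$ and*

$$
f_t=D\big(Df+\mathcal L_gu+\mathcal R_1\big)+\mathcal R_0,\qquad |\mathcal R_1|\le C_n(\mathsf A_n+\mathsf B_{n-1}),\qquad |\mathcal R_0|\le C_n\mathsf S_n. \tag{4.5}
$$

*Moreover, $|V^\beta\omega|+|\nabla V^\beta\omega|\le C_n\mathsf S_n$ for $|\beta|\le n-1$.*

*Proof.* The fields $V$ obey the Leibniz rule on $\{\cdot,\cdot,\cdot\}$, except that $\phi\partial_Y$ produces the extra term $-\phi'\{\cdot,\cdot,\cdot\}$. Thus

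$$
V^\alpha Dh=DV^\alpha h+\mathcal L_gh+\sum c(Y)\,\{V^{\beta_1}x_1,V^{\beta_2}x_2,V^{\beta_3}h\}. \tag{4.6}
$$

The coefficients are bounded, $\sum|\beta_i|\le n$, and each $|\beta_i|\le n-1$. In each bracket, at most one entry has order greater than $n/2$. For $h=u$ or $h=\omega$, the gradients of the other entries are bounded by Lemma 4.1. By (4.2), for $|\beta|\le n-1$,

$$
|\nabla V^\beta x|\le C_n\mathsf A_n,\qquad |\nabla V^\beta u|\le C_n(\mathsf A_n+\mathsf B_{n-1}).
$$

Taking $h=u$ in (4.6) gives $V^\alpha\omega=Df+\mathcal L_gu+\mathcal R_1$, with the stated bound on $\mathcal R_1$. In particular, $|V^\alpha\omega|\le C_n\mathsf S_n$.

Next take $h=\omega$ and use $u_t=D\omega+F$. The chain rule gives $|V^\alpha F|\le C_n\mathsf A_n$. We find $f_t=DV^\alpha\omega+\mathcal R_0$, where

$$
|\mathcal R_0|\le C_n\mathsf S_n+C_n\sum_{|\beta|\le n-1}|\nabla V^\beta\omega| .
$$

By (4.2), it remains to bound $DV^\beta\omega$ for $1\le|\beta|\le n-1$. This function equals $V^\beta u_t$ minus the remainder $\mathcal R_0$ associated with $\beta$. By induction on $n$, it is at most $C_n(\mathsf A_n+\mathsf S_{n-1})$. ∎

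### 4.3. The energy estimate

Let $d=1-|\operatorname{Im}x|^2/\rho^2$ and $\varpi=e^{-|Y-Y_0|}$, and set

$$
\|h\|^2=\int_{\rm tube}|h|^2\,\varpi\;d\!\operatorname{Re}x\;d\!\operatorname{Im}x\;dY .
$$

All estimates below are uniform in $Y_0\ge0$. Let $h$ be holomorphic in $x$. Cauchy's inequality on balls of radius $\rho d/4$, followed by Fubini's theorem, gives

$$
\|d^{3/2}\nabla_xh\|\le C\rho^{-1}\|d^{1/2}h\|. \tag{4.7}
$$

The operator $u\cdot\nabla_x$ acts on $h$ as the real vector field $(\operatorname{Re}u,\operatorname{Im}u)$, whose divergence is $2\operatorname{Re}\operatorname{div}_xu$. By (4.1), along trajectories,

$$
d_t=-\frac2{\rho^2}\Big(\operatorname{Im}u\cdot\operatorname{Im}x+\frac3{2\tau}|\operatorname{Im}x|^2\Big)\le-\frac{1-d}{2\tau}.
$$

The transport formula then gives

$$
\frac d{dt}\|dh\|^2+\frac1\tau\|d^{1/2}h\|^2\le2\operatorname{Re}\langle dh_t,dh\rangle+\frac{C_0}\tau\|dh\|^2. \tag{4.8}
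$$

For a small $\varepsilon>0$, and with $g,f$ as in Lemma 4.2, define

$$
\mathcal E_\alpha=\|df\|^2+\|dg\|^2+\varepsilon\tau\|d\nabla_xg\|^2+\varepsilon\tau^{-1}\|dDg\|^2,
$$
$$
\mathcal E_n=1+\sum_{1\le|\alpha|\le n}\mathcal E_\alpha,\qquad \mathcal D_n=\sum_{1\le|\alpha|\le n}\|dDV^\alpha u\|^2 .
$$

**Lemma 4.3.** *There is a constant $C_*\ge1$, depending only on $C_0$ and $\delta$ and **not on $n$**, such that under the hypotheses of Lemma 4.2,*

$$
\tau^{C_*}\mathcal E_n(t)+\int_0^t(T-s)^{C_*}\mathcal D_n(s)\,ds\le C_n .
$$

*Proof.* We apply (4.8) to each of the four functions in $\mathcal E_\alpha$.

*The function $f$.* We use (4.5) and integrate by parts, writing $D=q\partial_Y'$. There is no boundary term. We have $q\,\partial_Y'\bar f=(q/\bar q)\,\overline{Df}$, where bars now denote complex conjugation, and $\operatorname{Re}(q/\bar q)\ge\frac12$. Also $|\partial_Y'(q\varpi)|\le C_0\tau^{-1/2}\varpi$. With (4.4) and Young's inequality, this gives

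$$
\begin{aligned}
\frac d{dt}\|df\|^2+\frac1\tau\|d^{1/2}f\|^2+\frac12\|dDf\|^2\le{}&C_0\Big(\frac1\tau\|df\|^2+\|d\nabla_xg\|^2+\frac1{\tau^2}\|dDg\|^2\Big)\\
&+C_0\|d\mathcal R_1\|^2+2\|d\mathcal R_0\|\,\|df\| .
\end{aligned}
$$

*The function $\nabla_xg$.* It satisfies $\partial_t\partial_{x_i}g=\partial_{x_i}f-\partial_{x_i}u\cdot\nabla_xg$. Moreover,

$$
2\tau|\langle d\nabla_xf,d\nabla_xg\rangle|\le\|d^{1/2}\nabla_xg\|^2+\tau^2\|d^{3/2}\nabla_xf\|^2 .
$$

The first term on the right is absorbed by the left side of (4.8). For the second, we use (4.7) and $\tau^2/\rho^2=\delta^{-2}\tau^{-1}$. Hence

$$
\frac d{dt}\big(\tau\|d\nabla_xg\|^2\big)\le C_0\|d\nabla_xg\|^2+\frac{C_0}{\delta^2\tau}\|d^{1/2}f\|^2 .
$$

*The function $Dg$.* It satisfies $\partial_tDg=Df+(\operatorname{div}_xu)Dg-\omega\cdot\nabla_xg$. Hence

$$
\frac d{dt}\big(\tau^{-1}\|dDg\|^2\big)\le\|dDf\|^2+C_0\big(\|d\nabla_xg\|^2+\tau^{-2}\|dDg\|^2\big).
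$$

*The function $g$.* Since $g_t=f$, we have $\frac d{dt}\|dg\|^2\le C_0\tau^{-1}(\|dg\|^2+\|df\|^2)$.

Choose $\varepsilon\le\frac14$ with $\varepsilon C_0\le\delta^2$, and add the four inequalities. We obtain

$$
\mathcal E_\alpha'+\tfrac14\|dDf\|^2\le\frac{C_*}\tau\mathcal E_\alpha+C_0\|d\mathcal R_1\|^2+2\|d\mathcal R_0\|\,\|df\|,
$$

with $C_*$ independent of $\alpha$. By Lemma 4.2,

$$
\|d\mathcal R_1\|^2\le C_n(\mathcal E_n+\mathcal D_{n-1}),\qquad \|d\mathcal R_0\|^2\le C_n(\tau^{-1}\mathcal E_n+\mathcal D_n).
$$

Summing over $\alpha$ and using Young's inequality,

$$
\mathcal E_n'+\tfrac18\mathcal D_n\le\Big(\frac{C_*}\tau+\frac{C_n}{\sqrt\tau}\Big)\mathcal E_n+C_n\mathcal D_{n-1}.
$$

Here $\tau^{-1/2}$ is integrable, $\mathcal D_0=0$ and $\mathcal E_n(0)\le C_n/T$. The lemma follows from Grönwall's inequality and induction on $n$. ∎

### 4.4. Conclusion of the proof of Proposition 3.2

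*Step 1: pointwise bounds with a fixed loss.* Rescale $\operatorname{Im}x$ by $\rho$. Hardy's inequality removes the weight $d$ at the cost of one derivative, and $H^3\subset L^\infty$ in dimension four. So, for $h$ holomorphic in $x$,

$$
\sup|h|\le C\rho^{-1}\sup_{Y_0}\sum_{|\nu|\le4}\big(\|d\,\partial_x^\nu h\|+\|d\,\partial_Y'\partial_x^\nu h\|\big).
$$

By Lemma 4.1, converting these derivatives into Lagrangian ones costs a factor $C_0\tau^{-c}$, where $c$ is an absolute constant.

We apply this to $V^\beta x$ and $V^\beta\omega$, for $1\le|\beta|\le n-6$. By Lemma 4.2, the resulting integrands are bounded by $C_n\mathsf S_{n-1}$. Since $u=x_t$, we have $\mathsf B_{n-1}\le\mathsf A_n$, and so $\|d\,\mathsf S_{n-1}\|^2\le C_n\tau^{-1}\mathcal E_n$. Lemma 4.3 then provides an integer $\mathsf j$, independent of $n$, such that

$$
|V^\beta x|+|V^\beta\omega|\le C_n\tau^{-\mathsf j+1/2}\qquad(1\le|\beta|\le n-6).
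$$

*Step 2: removal of the loss.* The fields $V$ include $\partial_t$, and backward trajectories stay in the tube. We integrate the last bound $\mathsf j$ times along trajectories, using the bounds on the initial values. This gives

$$
|V^\beta(x-X)|+|V^\beta\omega|\le C_n\qquad(|\beta|\le n-6-\mathsf j). \tag{4.9}
$$

In particular, for $|\beta|\le n-7-\mathsf j$, these functions vary by at most $C_nT$ along each trajectory.

*Step 3: closing the bootstrap.* The constants are chosen in the following order.

1. For $|\beta|\le6$, let $M_\beta$ be $1$ plus the initial bound. This fixes $C_0$, $\delta$, $C_*$ and $\mathsf j$.
2. Let $N=2\mathsf j+20$, and define $M_\beta$ in the same way for $|\beta|\le N/2+2$.
3. Choose $T_0$ so that $C_NT_0\le\frac14$.

Since $N-7-\mathsf j\ge N/2+2$, Step 2 strictly improves $(H_{N/2+2})$. By continuity, this hypothesis holds throughout.

For $n\ge N$, (4.9) supplies the hypothesis of Lemma 4.2 at order $n+1$. So (4.9) holds for every $n$, by induction. Repeated use of (4.3) then bounds all normal derivatives near the wall. This gives (3.2).

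*Step 4: continuation.* Let $t_2\le t_1$ be the supremum of the times up to which the solution is regular with radius $\rho$, with $t_2=0$ if there is no such time. On $[0,t_2)$, Steps 1–3 apply with $\theta\delta$ in place of $\delta$, for each $\theta\in[\frac12,1)$, and the constants do not depend on $\theta$. Letting $\theta\to1$ gives (3.2) and (4.1) on the whole tube.

If $t_2<T$, the solution therefore has a limit at $t_2$ that satisfies the hypotheses of Proposition 2.1, with $R_0=\rho(t_2)$ and $L=\frac5{4(T-t_2)}$. For $t_2=0$, this follows from the observation after Lemma 4.1.

Take $L'=\frac7{5(T-t_2)}$. Then $R_0e^{-L'(t-t_2)}\ge\rho(t)$, so the solution continues beyond $t_2$ with radius $\rho$. The junction is smooth, because the equations determine all time derivatives. By uniqueness, the continuation agrees with the given solution. Hence $t_2=t_1$, and the solution extends beyond $t_1$ if $t_1<T$. ∎

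## 5. Local in time solution

In this section we prove Proposition 2.1. All derivatives are now taken in the coordinates $(t,x,Y)$, and constants may depend on the data $(u_0,q_0)$ at time $t_0$.

Let $R(t)=R_0e^{-L'(t-t_0)}$ and $d=1-|\operatorname{Im}x|^2/R^2$. Along the field $u_0$, the weight satisfies $d_t\le-2(L'-L)(1-d)$. So (4.7) and (4.8) hold for this field, with $\rho$ and $\tau$ replaced by constants.

For a unit interval $I\subset[0,\infty)$, set

$$
|w|_{s,j}^2=\sum_{|\nu|\le10,\ i\le j}\int_{\{|\operatorname{Im}x|<R\}\times I}d^{2s}\,|\partial_x^\nu\partial_Y^iw|^2 .
$$

The Hardy and Sobolev inequalities, together with (4.7), give

$$
|w_1w_2|_{s,j}\le C|w_1|_{1,1}|w_2|_{s,j}\quad\big(s\in\{1,\tfrac32\},\ j\in\{0,1\}\big),\qquad |\nabla_xw|_{3/2,1}\le C|w|_{1/2,1}. \tag{5.1}
$$

On $[t_0,t_0+h]$, we use the norm

$$
|||(w,p)|||=\sup_I\Big(\big\||w|_{1,1}+|p|_{1,1}\big\|_{L^\infty_t}+\big\||w|_{1/2,1}+|p|_{1/2,1}+|w|_{1,2}\big\|_{L^2_t}\Big).
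$$

*Step 1: the linear problem.* Consider

$$
w_t+u_0\cdot\nabla_xw-q_0^2w_{YY}=f_1+f_2,\qquad p_t+u_0\cdot\nabla_xp=q_0\operatorname{div}_xw+f_3,
$$

with zero initial values and $w=f_2=0$ at $Y=0$. We claim that, for $h\le1$,

$$
|||(w,p)|||\le C\sup_I\big\||f_1|_{1,0}+|f_2|_{3/2,1}+|f_3|_{3/2,1}\big\|_{L^2_t}. \tag{5.2}
$$

Let $W=\partial_x^\nu w$. We test its equation first with $d^2\varpi\overline W$, and then with $-d^2\partial_Y(\varpi\overline W_Y)$. By (4.8) and $\operatorname{Re}q_0^2\ge c$, the two tests control $dW$ and $dW_Y$ in $L^\infty_tL^2$. They also control $d^{1/2}W$, $d^{1/2}W_Y$ and $dW_{YY}$ in $L^2_tL^2$.

In the second test, we integrate by parts in the transport term and in $f_2$, both of which vanish at the wall. The resulting term $\partial_Yu_0\cdot\nabla_xW$ contributes at most $C\|d^{1/2}W\|\,\|d^{1/2}W_Y\|$, by (4.7). Its first factor has already been controlled by the first test.

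The commutators with $u_0\cdot\nabla_x$ are handled by Grönwall's inequality. Those with $q_0^2\partial_Y^2$ contain fewer $x$-derivatives and are handled by induction on $|\nu|$.

Next, we apply (4.8) to $\partial_x^\nu p$ and then to $\partial_x^\nu p_Y$. The source $q_0\operatorname{div}_xw$ is controlled by (5.1), and the term $\partial_Yu_0\cdot\nabla_x\partial_x^\nu p$ is treated as above. Summing the sources over unit intervals against $\varpi$ gives (5.2).

For existence, we truncate the Fourier series in $x$. This is an orthogonal projection for all the norms above, so the truncated problems satisfy the same estimate. They are linear parabolic systems in $(t,Y)$ coupled with ODEs, and we pass to the weak limit.

*Step 2: the fixed point.* Write $u=u_0+w$ and $q=q_0+p$. Then (2.2) is the linear problem above, with $f_2=-w\cdot\nabla_xw$ and

$$
f_1=F-(u_0+w)\cdot\nabla_xu_0+q^2\partial_Y^2u_0+(q^2-q_0^2)w_{YY}+q\,q_Yu_Y,
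$$
$$
f_3=q\operatorname{div}_xu_0-u\cdot\nabla_xq_0+p\operatorname{div}_xw-w\cdot\nabla_xp .
$$

The terms that are constant or linear in $(w,p)$ are bounded in $L^\infty_t$, so they gain a factor $\sqrt h$ in (5.2). By (5.1), the remaining terms are bounded bilinear or trilinear expressions for the norm $|||\cdot|||$. So the solution map is a contraction on a fixed small ball, provided $h$ is small. Its fixed point has norm $O(\sqrt h)$ and is real for real $x$.

Any regular solution lies in this ball on a sufficiently thin tube and a sufficiently short time interval. This proves uniqueness.

*Step 3: smoothness.* For small $h$, we have $\operatorname{Re}q^2\ge c/2$ and $|\nabla_xu|<L'$. So backward trajectories stay in the tube. On smaller tubes, Cauchy's inequality shows that $x$-derivatives cost no regularity.

The transport equation then shows that $q$ and $q_t$ are as regular in $(t,Y)$ as $u$, in the uniformly local parabolic Sobolev scale. For fixed $x$, the equation for $u$ is parabolic in $(t,Y)$ and has compatible data. So $u$ has one more parabolic derivative than $q$.

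Iterating, all derivatives of $u$ and $q$ are bounded on smaller tubes. The same holds for $X-x$, since the label map $X$ is transported by $u$. ∎
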